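\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathcal A}
\newcommand{\Hil}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\cB}{\overline B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Prob}{Prob}

\title[``Half-bolic'' spaces and the Novikov conjecture]{Groups embedding in
``half-bolic'' spaces, property A and the Novikov conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kasparov and Skandalis proved that the Baum--Connes map is injective for groups
acting properly on weakly bolic, weakly geodesic spaces of bounded geometry.
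Weak bolicity consists of a smoothness condition and a convexity condition. We
show that either one suffices, and that a coarse embedding can replace the
action. Under bounded geometry the convexity condition, even in a much weaker
form, implies property A. In particular, all the groups considered by Kasparov
and Skandalis are exact.
\end{abstract}
\maketitle

\section{Introduction}

This paper started from the question of which hypotheses are really needed in
the following theorem of G.~Kasparov and G.~Skandalis \cite[Theorem 5.2]{KS}: if
a discrete group acts properly and isometrically on a weakly bolic, weakly
geodesic space of bounded coarse geometry, then its Baum--Connes map is
injective for all coefficients. Weak bolicity is the conjunction of a smoothness
condition (B1) and a strict convexity condition (B2$'$). The proof in \cite{KS}
uses both. The second makes a certain operator Fredholm, and the first makes it
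invariant modulo compact operators. It turns out that each condition is enough
without the other.

We prove:

\begin{theorem}\label{main}
Let $\Gamma$ be a countable group which embeds coarsely into a metric space $X$
of bounded coarse geometry. Assume that
\begin{itemize}
\item[a)] $X$ satisfies {\rm(B2$'$)}, or merely has quasi-convex balls; or
\item[b)] $X$ is weakly geodesic and satisfies {\rm(B1)}.
\end{itemize}
Then $\Gamma$ has a $\gamma$-element. Consequently the reduced Baum--Connes map
of $\Gamma$ is split injective for all coefficients, and $\Gamma$ satisfies the
Novikov conjecture.
\end{theorem}

\begin{itemize}
\item[--] The metric conditions are given in Section 2. Quasi-convexity of balls
is what remains of (B2$'$) when strict convexity is dropped and the additive
errors are allowed to grow like any power $t^\theta$, $\theta<1$, of the
distance.
\item[--] Bounded coarse geometry and coarse embeddings are recalled in
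Section 3. The orbit map of a proper isometric action is a coarse embedding.
\end{itemize}

Case a) follows from a purely geometric statement.

\begin{theorem}\label{propA}
Every metric space of bounded coarse geometry with quasi-convex balls has
property A. In particular, this holds for every weakly bolic space of bounded
coarse geometry, and every countable group which embeds coarsely into such a
space is exact.
\end{theorem}

No further hypothesis can be deleted from the theorem of \cite{KS}:

\begin{theorem}\label{sharp}
Consider the four conditions: bounded coarse geometry {\rm(BG)}, weakly geodesic
{\rm(WG)}, {\rm(B1)} and {\rm(B2$'$)}. A set of these conditions on $X$ forces
the reduced Baum--Connes map to be injective for every countable group acting
properly and isometrically on $X$ if and only if it contains
\[
\{\mathrm{(BG)},\mathrm{(B2')}\}\qquad\text{or}\qquad
\{\mathrm{(BG)},\mathrm{(WG)},\mathrm{(B1)}\}.
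\]
\end{theorem}

The ``only if'' part rests on the counterexample to injectivity in the recent
preprint \cite{OA}. Nothing else in this paper depends on that preprint.

Injectivity is known for groups with property A \cite{Y,Hi}, and for groups
which embed coarsely into Hilbert space \cite{STY}; these groups have a
$\gamma$-element \cite{Tu}. For results on Banach and Hilbert--Hadamard spaces
see \cite{KY,GWY,TY}. To our knowledge the groups of \cite{KS} were not known to
fall under any of these theorems. Fukaya and Oguni \cite{FO} proved the coarse
Baum--Connes conjecture for coarsely convex spaces, a condition on the distance
between two paths and not on balls. The results closest to Theorem \ref{propA}
are that of Peteranderl and Stadler \cite{PS}, who showed that groups acting
properly and cocompactly on CAT(0) spaces have property A, and that of
\cite{BCGO} on a class of systolic complexes. Theorem \ref{propA} needs neither
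a cocompact action nor convexity of the distance function. It applies, for
instance, to all CAT(0) spaces of bounded coarse geometry, and more generally to
geodesic spaces of bounded coarse geometry whose balls are convex.

The two halves of bolicity are used in different ways.

For Theorem \ref{propA}, we minimize an energy penalized by entropy. If property
A fails, the minimizers are probability measures of arbitrarily large radius $R$
on which all Lipschitz functions have Gaussian concentration, at a scale only
slightly larger than $\sqrt R$. Take many independent samples from such a
measure, and move a point a short way towards each of them in turn.
Quasi-convexity and concentration ensure that no move undoes the earlier ones.
The final point is therefore unusually close to all the samples. A ball of
radius $3R$ has too few points for this to be likely.

Condition (B1) gives a random step towards a distant point, whose law varies
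slowly with that point. From such steps we construct a nonlinear map $\Phi_x$,
with values in a Hilbert space $\Hil$, which pushes mass towards $x\in\Gamma$.
The dual Dirac element is Clifford multiplication by the vector field
$u-\Phi_x(u)$, in a proper ideal of the algebra $\A(\Hil)$ of \cite{HKT,HK}. No
Rips complex appears, and this is why no convexity is needed.

Several ingredients are borrowed. The Dirac element, the space of measures of
mass greater than $1/2$, and the use of square roots of slowly varying
probability measures all come from \cite{KS}. Bott elements were pulled back by
nonlinear maps in \cite{CGM} and \cite{KY}. In Section 4 we use Elek's criterion
for property A \cite{E}, the IMS localization formula, and Herbst's argument
(see \cite{Le}). Entropy was applied to property A by Ozawa \cite{O2}. The
exponent $1/2$ already occurs in the criterion of Guentner and Kaminker
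\cite{GK}, and Tessera \cite{Te} characterized the failure of Hilbert space
embeddability by Poincar\'e inequalities.

Two questions are left open. We have not been able to decide whether the spaces
in Theorem \ref{main}.b) have property A. We also prove nothing about
surjectivity of the Baum--Connes map; see \cite{La,MTY} for results on this
under stronger assumptions.

The sections are arranged in this way:
\begin{itemize}
\item[--] Sections 2 and 3 contain the definitions and their first consequences.
\item[--] Theorem \ref{propA} is proved in Section 4.
\item[--] Section 5 states a criterion for the existence of a $\gamma$-element,
and Section 6 verifies it in our two cases.
\item[--] Sections 7 and 8 prove the criterion and complete the proofs of
Theorems \ref{main} and \ref{sharp}.
\end{itemize}

Our notation for equivariant $KK$-theory is that of \cite{KS}. \emph{Groups are
countable and discrete, coefficient algebras are separable, and proper
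$\Gamma$-spaces are locally compact and second countable.} We write $\cB(x,r)$
for a closed ball, and $\Prob(S)\subset\ell^1(S)$ for the set of probability
measures on a countable set $S$.

\section{The two halves of bolicity}

Let $(X,d)$ be a metric space and $\delta>0$. We recall three conditions from
\cite[\S2]{KS}. When $\delta$ is not mentioned, they are required for some
$\delta$.

\begin{definition}
The space $X$ is \emph{weakly geodesic} if, given $x,y\in X$ and
$0\le t\le d(x,y)$, one can find $a\in X$ with $d(x,a)\le t+\delta$ and
$d(a,y)\le d(x,y)-t+\delta$. It is \emph{weakly bolic} if it satisfies both of
the following conditions.
\begin{itemize}
\item[(B1)] To each $r>0$ there corresponds $R>0$ such that
\[ d(x,t)+d(y,z)\le d(x,z)+d(y,t)+2\delta \]
whenever $d(x,y)+d(z,t)\le r$ and $d(x,z)+d(y,t)\ge R$.
\item[(B2$'$)] There is a map $m:X\times X\to X$ such that the distances from
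$m(x,y)$ to $x$ and to $y$ are within $\delta$ of $d(x,y)/2$, and
\[ d(m(x,y),z)<\max(d(x,z),d(y,z))+2\delta \]
for all $z$. In addition, for each $p>0$ and all sufficiently large $N$, the
inequalities $d(x,z)\le N$, $d(y,z)\le N$ and $d(x,y)>N$ imply
$d(m(x,y),z)<N-p$.
\end{itemize}
\end{definition}

\begin{definition}\label{qc}
We say that $X$ has \emph{quasi-convex balls} if there are a map
$m:X\times X\to X$ and a function $e(t)=C(1+t^\theta)$, with $C>0$ and
$0<\theta<1$, such that for all $x,y,z\in X$,
\begin{align*}
\max\big(d(x,m(x,y)),\,d(y,m(x,y))\big)&\le \tfrac12 d(x,y)+e(d(x,y)),\\
d(z,m(x,y))&\le\max(d(z,x),d(z,y))+e(d(x,y)).
\end{align*}
\end{definition}

The first sentence of (B2$'$) already implies this condition. The next two
lemmas show how each half of bolicity produces a short step towards a distant
point.

\begin{lemma}\label{halving}
Assume that $X$ has quasi-convex balls. Let $D>0$ and $w=e(D)$, and suppose that
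$2w\le D$. For every integer $j\ge0$ and all $p,y\in X$ with $d(p,y)\le D$,
there is a point $a=a_j(p,y)$ such that
\begin{itemize}
\item[a)] $d(p,a)\le2^{-j}d(p,y)+2w$;
\item[b)] $d(y,a)\le(1-2^{-j})\,d(p,y)+2jw$;
\item[c)] $d(z,a)\le\max(d(z,p),d(z,y))+jw$ for all $z\in X$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $a_0=y$ and $a_{i+1}=m(p,a_i)$. By induction $d(p,a_i)\le D$, so the error
at each step is at most $w$. Assertions a) and c) follow by induction. Moreover
\[ d(a_i,a_{i+1})\le\tfrac12d(p,a_i)+w\le2^{-i-1}d(p,y)+2w, \]
and summation over $i<j$ gives b).
\end{proof}

\begin{lemma}\label{descent}
Assume that $X$ is weakly geodesic and satisfies {\rm(B1)}, both with constant
$\delta$. Put $r=4\delta+1$. For every $s>0$ there is $R_0$ with the following
property: if $d(o,y)\ge R_0$, then some $a\in\cB(o,r)$ satisfies
\[ d(a,y')\le d(o,y')-1\qquad\text{for all }y'\in\cB(y,s). \]
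\end{lemma}

\begin{proof}
Taking $t=3\delta+1$, we find $a\in\cB(o,r)$ with
$d(a,y)\le d(o,y)-2\delta-1$. For $y'\in\cB(y,s)$ we have
$d(a,o)+d(y,y')\le r+s$. If $R_0$ is large enough in terms of $r+s$, condition
(B1) applies to the quadruple $a,o,y,y'$. It gives
\[ d(a,y')\le d(o,y')+d(a,y)-d(o,y)+2\delta\le d(o,y')-1.\qedhere \]
\end{proof}

\section{Bounded geometry}

\begin{definition}
The space $X$ has \emph{bounded coarse geometry} if, for some $\delta>0$ and
every $R$, the $\delta$-separated subsets of balls of radius $R$ have uniformly
bounded cardinality. It is \emph{uniformly locally finite} if, for every $R$,
the balls of radius $R$ themselves have uniformly bounded cardinality.
\end{definition}

A map $f:\Gamma\to X$ is a \emph{coarse embedding} if
$\sup_k d(f(k),f(kg))<\infty$ for each $g\in\Gamma$, and the set
$\{k^{-1}k' : d(f(k),f(k'))\le t\}$ is finite for each $t$. An isometric action
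is called \emph{proper} if its orbit maps are coarse embeddings. For proper
metric spaces, the setting of \cite[\S3]{KS}, this is the usual notion.

Let $X$ have bounded coarse geometry, and let $X'$ be a maximal
$\delta$-separated subset. Then $X'$ is uniformly locally finite, and each point
of $X$ is within $\delta$ of $X'$. Condition (B1) passes to every subspace.
Moving points by at most $\delta$, we see that $X'$ is weakly geodesic if $X$
is, that $X'$ has quasi-convex balls if $X$ does, and that a group which embeds
coarsely into $X$ embeds coarsely into $X'$. We may therefore work with
uniformly locally finite spaces.

Such a space has \emph{property A} \cite{Y} if, for all $\eps,t>0$, there are
$R$ and measures $\xi_x\in\Prob(\cB(x,R))$ such that
$\|\xi_x-\xi_y\|_1\le\eps$ whenever $d(x,y)\le t$. This property is inherited
under coarse embeddings (see \cite{NY}). Property A for a space $X$ of bounded
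coarse geometry means property A for $X'$. For a group with a proper left
invariant metric it is equivalent to exactness \cite{O1}.

\begin{lemma}\label{growth}
Let $X$ be uniformly locally finite with quasi-convex balls. There is $T>0$ such
that the graph obtained by joining distinct points at distance $\le T$ is
connected, has bounded degree, and is quasi-isometric to $X$ by the identity
map. Hence there is $L\ge1$ such that, for all $x\in X$ and $t\ge0$,
\begin{equation}\label{exp}
|\cB(x,t)|\le\exp(L(t+1)).
\end{equation}
\end{lemma}

\begin{proof}
Choose $T$ so that $e(t)\le t/4$ for $t\ge T$. Let $t_0=d(x,y)>T$, put
$t_{i+1}=t_i/2+e(t_i)$, and let $n$ be the first index with $t_n\le T$. By
inserting midpoints $n$ times, we join $x$ to $y$ by $2^n$ steps of length at
most $t_n$. For $i<n$ we have $t_i\ge(4/3)^{n-1-i}T$, so
$\sum_{i<n}e(t_i)/t_i$ is bounded independently of $x$ and $y$. Since $t_n>T/2$
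and
\[ 2^nt_n=t_0\prod_{i<n}\big(1+2e(t_i)/t_i\big), \]
the number $2^n$ is at most a constant times $d(x,y)$. All the assertions
follow.
\end{proof}

\begin{lemma}\label{kernel}
Let $X$ be uniformly locally finite and weakly geodesic, and assume {\rm(B1)}.
Let $r$ be as in Lemma \ref{descent}. For every $\eps>0$ there are $R_0$ and
measures $\pi(o,y)\in\Prob(\cB(o,r))$, defined for $d(o,y)\ge R_0$, such that
\begin{itemize}
\item[a)] $d(a,y)\le d(o,y)-1$ for every $a$ in the support of $\pi(o,y)$;
\item[b)] $\|\pi(o,y)-\pi(o,y')\|_1\le\eps\,d(y,y')$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $K$ bound the cardinality of the balls of radius $r$, put $s=2K/\eps$, and
take $R_0$ from Lemma \ref{descent}. Fix $o$. For $a\in\cB(o,r)$ set
\[ D_a=\{y : d(a,y)\le d(o,y)-1\},\qquad u_y(a)=\min(s,\,d(y,X\setminus D_a)). \]
Then $\|u_y-u_{y'}\|_1\le Kd(y,y')$. If $d(o,y)\ge R_0$, Lemma \ref{descent}
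gives $\|u_y\|_1\ge s$. The measures $\pi(o,y)=u_y/\|u_y\|_1$ have the required
properties.
\end{proof}

\section{Concentration and property A}

In this section $X$ is an infinite, uniformly locally finite space with
quasi-convex balls. With $\theta$ as in Definition \ref{qc}, we put
$\alpha=(1-\theta)/10$.

\begin{definition}
The \emph{radius} of a finitely supported probability measure $\mu$ on $X$ is
\[ R=\min_{p\in X}\int d(p,x)\,d\mu(x). \]
We call $\mu$ \emph{concentrated} if $R>0$ and, for every $1$-Lipschitz function
$F:X\to\R$ and every $s\in[0,R]$,
\begin{equation}\label{conc}
\mu\Big\{F\ge\int F\,d\mu+s\Big\}\le\exp(-s^2/R^{1+\alpha}).
\end{equation}
\end{definition}

\begin{proposition}\label{anti}
The radii of the concentrated measures on $X$ are bounded.
\end{proposition}

\begin{proof}
Suppose that $\mu$ is concentrated and that its radius $R$, attained at a point
$o$, is large. All estimates below depend on $\mu$ only through $R$. Let $j$ be
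the integer with $R^{2\alpha}\le2^j<2R^{2\alpha}$, and put
\[ r=2^{-j}R,\qquad k=\lceil R^{6\alpha}\rceil,\qquad w=e(5R), \]
\[ K=\exp(L(6r+1)),\qquad q=\exp(-R^{1-\alpha}/16). \]
Thus $\frac12R^{1-2\alpha}<r\le R^{1-2\alpha}$, whereas
$kjw=O(R^{1-4\alpha}\log R)$. For large $R$ we therefore have
\begin{equation}\label{param}
(k+1)jw\le r/4,\qquad r\le R/2,\qquad 2k^2K^2q\le1/2 .
\end{equation}
Let $G=\cB(o,R+r/4)$ and $P=\cB(o,3R)$. Since
$r^2/R^{1+\alpha}\ge\frac14R^{1-5\alpha}$, inequality \eqref{conc} gives
$\mu(G)\ge1/2$ for large $R$.

\smallskip\noindent\emph{One move.}
We first note that
\begin{equation}\label{nbhd}
\mu(E)>q\quad\Longrightarrow\quad\mu\{x : d(x,E)\ge R/2\}\le q .
\end{equation}
Indeed, let $F=d(\cdot,E)$. Inequality \eqref{conc} for $-F$ and $s=R/4$ shows
that $\int F\,d\mu<R/4$. The same inequality for $F$ then gives \eqref{nbhd}.

For $p\in P$ and $y\in G$, let $a(p,y)=a_j(p,y)$ be the point given by Lemma
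\ref{halving} with $D=5R$. It lies in $\cB(p,6r)$, so the map $a(p,\cdot)$
divides $G$ into at most $K$ fibers. Let $N(p)$ be the union of the fibers of
measure $\le q$ and of the sets $\{x : d(x,E)\ge R/2\}$, where $E$ runs over the
remaining fibers. By \eqref{nbhd}, $\mu(N(p))\le Kq$.

If $x,y\in G\setminus N(p)$, the fiber of $y$ contains a point $y'$ with
$d(x,y')<R/2$. Since $a(p,y)=a(p,y')$, Lemma \ref{halving}.c) gives
\begin{equation}\label{weak}
d(x,a(p,y))\le\max(d(x,p),R/2)+jw .
\end{equation}
For $p\notin P$ we set $a(p,y)=p$ and $N(p)=\emptyset$.

\smallskip\noindent\emph{Successive moves.}
Let $x_1,\dots,x_k$ be independent random points whose law is $\mu$ conditioned
on $G$. This law is at most $2\mu$. Define
\[ p_0=o,\qquad p_i=a(p_{i-1},x_i)\quad(1\le i\le k). \]
Fix $i,l\in\{1,\dots,k\}$, and fix all the sample points except $x_l$. The
points $p_0,\dots,p_{l-1}$ are then fixed. The point $p_l$ takes at most $K$
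values, and it determines all the later ones. So $p_{i-1}$ takes at most $K$
values, and the event $x_l\in N(p_{i-1})$ has probability at most $2K^2q$. By
\eqref{param}, with probability at least $1/2$ none of these $k^2$ events
occurs. Assume that this is the case.

By induction on $i$, using \eqref{weak}, we have $p_i\in P$ and
\[ d(x_l,p_i)\le R+r/4+ijw\qquad\text{for all }l. \]
(The membership in $P$ follows from $d(o,p_i)\le d(o,x_1)+d(x_1,p_i)\le3R$.) At
step $l$, Lemma \ref{halving}.b) gives the better bound
\[ d(x_l,p_l)\le(1-2^{-j})\big(R+r/4+(l-1)jw\big)+2jw\le R-3r/4+(l+1)jw . \]
The right side exceeds $R/2$. By \eqref{weak}, each later step raises this bound
by at most $jw$. In view of \eqref{param},
\[ d(x_l,p_k)\le R-r/2\qquad(1\le l\le k). \]

\smallskip\noindent\emph{Counting.}
We have shown that, with probability at least $1/2$, all the $x_l$ lie in one
ball $\cB(p,R-r/2)$ with $p\in P$. But $\int d(p,x)\,d\mu(x)\ge R$ for every
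$p$. Applying \eqref{conc} to $-d(p,\cdot)$, we see that each such ball has
$\mu$-measure at most $\exp(-R^{1-5\alpha}/16)$. Summing over $p\in P$ and using
\eqref{exp}, we obtain
\[ \frac12\le\exp(L(3R+1))\cdot2^k\cdot\exp(-R^{1+\alpha}/16). \]
This is false for large $R$.
\end{proof}

We shall use the following theorem of Elek \cite[Theorem 1]{E}. \emph{An
infinite graph of bounded degree has property A provided that, for every
$\eps>0$, there is $M$ such that each nonempty finite subgraph $Y$ contains a
nonempty set $E$ of at most $M$ vertices, of which at most $\eps|E|$ are
adjacent in $Y$ to a vertex outside $E$.}

\begin{proof}[Proof of Theorem \ref{propA}]
By Section 3 it is enough to treat the space $X$ of this section. We regard it
as the graph of Lemma \ref{growth}, with degrees at most $\Delta$ and with edges
of $d$-length at most $T$. Fix $\eps>0$ and a nonempty finite subgraph $Y$. Sums
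over $xy$ will run over the unoriented edges of $Y$. Put
\[ \E(f)=\sum_{xy}(f(x)-f(y))^2,\qquad H(\mu)=-\sum_x\mu(x)\log\mu(x), \]
\[ \Psi(t)=-\eps(1+t)^{-\alpha/2}. \]
The function $\Psi$ is increasing and concave on $\R_+$, with values in
$[-\eps,0)$.

Let $f$ minimize $\E(f)+\Psi(H(f^2))$ among the nonnegative unit vectors of
$\ell^2(Y)$. Comparison with the constant vector shows that $\E(f)\le\eps$. Put
$\mu=f^2$ and $H=H(\mu)$, and let $R$ be the radius of $\mu$, attained at $o$.
By Jensen's inequality and \eqref{exp},
\begin{equation}\label{HR}
H\le2LR+\log\sum_{x\in X}\exp(-2L\,d(o,x))\le2LR+3L .
\end{equation}
We shall bound $R$, and hence $H$, independently of $Y$.

\smallskip\noindent\emph{A logarithmic Sobolev inequality.}
For positive functions $u$ and $\varphi$ on $Y$, put
\[ \Ent(u)=\int u\log\frac{u}{\int u\,d\mu}\,d\mu\ \ge0,\qquad
\mathcal D(\varphi)=\sum_{xy}f(x)f(y)(\varphi(x)-\varphi(y))^2 . \]
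For small $s>0$ let $g_1=s^{1/2}\varphi$ and $g_2=(1-s\varphi^2)^{1/2}$. Set
$c_i=\int g_i^2\,d\mu$ and $f_i=c_i^{-1/2}g_if$. The $f_i$ are nonnegative unit
vectors and $c_1+c_2=1$. Expanding, and using $g_1^2+g_2^2=1$, we get
\begin{align*}
\sum_ic_i\,\E(f_i)&=\E(f)+\mathcal D(g_1)+\mathcal D(g_2)
   =\E(f)+s\,\mathcal D(\varphi)+O(s^2),\\
\sum_ic_i\,H(f_i^2)&=H-\Ent(g_1^2)-\Ent(g_2^2)\le H-s\Ent(\varphi^2).
\end{align*}
Since $\Psi$ lies below its tangent at $H$, the second line implies
\[ \sum_ic_i\,\Psi(H(f_i^2))\le\Psi(H)-s\,\Psi'(H)\Ent(\varphi^2). \]
We add this to the first line, use the minimality of $f$, and let $s\to0$. The
result is
\begin{equation}\label{LSI}
\Psi'(H)\,\Ent(\varphi^2)\le\mathcal D(\varphi).
\end{equation}

\smallskip\noindent\emph{Herbst's argument.}
Let $F$ be $1$-Lipschitz, $0<t\le1$, and $\varphi=\exp(tF/2)$. On an edge $xy$,
\[ (\varphi(x)-\varphi(y))^2
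=4\varphi(x)\varphi(y)\sinh^2\frac{t(F(x)-F(y))}4
\le4t^2\sinh^2(T/4)\,\varphi(x)\varphi(y). \]
Also $\sum_{xy}(f\varphi)(x)(f\varphi)(y)\le\frac\Delta2\int\varphi^2d\mu$.
Hence \eqref{LSI} gives
\[ \frac{d}{dt}\Big(\frac1t\log\int\exp(tF)\,d\mu\Big)
=\frac{\Ent(\varphi^2)}{t^2\int\varphi^2d\mu}\le c,
\qquad\text{where }c=\frac{2\Delta\sinh^2(T/4)}{\Psi'(H)} . \]
The expression being differentiated tends to $\int F\,d\mu$ as $t\to0$.
Integration and Markov's inequality yield
\[ \mu\Big\{F\ge\int F\,d\mu+s\Big\}\le\exp(ct^2-ts)\qquad(0\le t\le1). \]
By \eqref{HR}, $c\le C_1\eps^{-1}(1+R)^{1+\alpha/2}$, where $C_1$ depends only
on $X$. So there is $R_1$, independent of $Y$, such that $R\ge R_1$ implies
$c\le R^{1+\alpha}/4$ and $R^\alpha\ge2$. In that case the choice
$t=2s/R^{1+\alpha}$ shows that $\mu$ is concentrated. By Proposition \ref{anti}
and \eqref{HR}, we conclude that $H\le H_0$ for some $H_0>0$ independent of $Y$.

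\smallskip\noindent\emph{A small set with small boundary.}
Put $\tau=\exp(-2H_0)$. The points with $\mu(x)\le\tau$ have total mass at most
$1/2$. Therefore the function $g=\max(\mu-\tau/2,0)$ has sum at least $1/4$. Its
support has at most $2/\tau$ points. By the Cauchy--Schwarz inequality,
\[ \sum_{xy}|g(x)-g(y)|\le\sum_{xy}|f(x)-f(y)|\,(f(x)+f(y))
\le(2\Delta\eps)^{1/2}. \]
The left side is the integral over $s>0$ of the number of edges of $Y$ leaving
$\{g>s\}$, and the sum of $g$ is the integral of $|\{g>s\}|$. So for some
nonempty level set $E$, at most $4(2\Delta\eps)^{1/2}|E|$ edges of $Y$ leave
$E$. Since $|E|\le2/\tau$ and $\eps$ is arbitrary, Elek's theorem applies.
\end{proof}

\section{Novikov's conjecture: the general framework}

For a $\Gamma$-algebra $A$, let
\[ \beta^A_{\rm red}:RK^\Gamma_*(\underline E\Gamma;A)\to
K_*(C^*_{\rm red}(\Gamma,A)) \]
be the reduced Baum--Connes map. Its injectivity for $A=\C$ implies the Novikov
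conjecture (see \cite[\S5]{KS}). For a $\Gamma$-space $Y$, let $p_Y^*$ be the
natural map from $KK^\Gamma(\cdot,\cdot)$ to $RKK^\Gamma(Y;\cdot,\cdot)$.

\begin{definition}
A \emph{$\gamma$-element} for $\Gamma$ is a product $\gamma=\eta\otimes_\A d$,
where $\A$ is a proper $\Gamma$-algebra, $\eta\in KK_i^\Gamma(\C,\A)$ and
$d\in KK_i^\Gamma(\A,\C)$, such that $p_Y^*(\gamma)=1_Y$ for every proper
$\Gamma$-space $Y$.
\end{definition}

The following consequence is standard.

\begin{proposition}\label{split}
If $\Gamma$ has a $\gamma$-element, then $\beta^A_{\rm red}$ is split injective
for every $\Gamma$-algebra $A$.
\end{proposition}

\begin{proof}
The map $\beta_{\rm red}^{\A\otimes A}$ is an isomorphism because $\A\otimes A$
is proper \cite[5.11]{KS}. The Baum--Connes maps commute with the product by
$\eta$ \cite[5.3]{KS}, and $\gamma$ acts as the identity on
$RK_*^\Gamma(\underline E\Gamma;A)$ \cite[proof of 5.12]{KS}. So
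$d_*\circ(\beta_{\rm red}^{\A\otimes A})^{-1}\circ\eta_*$ is a left inverse of
$\beta^A_{\rm red}$.
\end{proof}

We now isolate the data from which a $\gamma$-element will be built. One should
think of $h(\omega,x)$ below as the distance from $\omega$ to $x$, although no
triangle inequality is required.

\begin{definition}
A \emph{height function} for $\Gamma$ consists of a nonempty countable free
$\Gamma$-set $\Omega$ and a function $h:\Omega\times\Gamma\to\R_+$, with
$h(g\omega,gx)=h(\omega,x)$, which satisfies two conditions.
\begin{itemize}
\item[(H1)] The sets $\Omega_x(t)=\{\omega : h(\omega,x)\le t\}$ are finite. For
each $g\in\Gamma$, the number
$|g|=\sup_{\omega,x}|h(\omega,x)-h(\omega,xg)|$ is finite.
\item[(H2)] For every $\eps>0$ and every finite $E\subset\Gamma$, there are $R$
and an equivariant map $\psi:\Omega\times\Gamma\to\Prob(\Omega)$ such that
$\psi(\omega,x)$ is supported in $\Omega_x(\max(h(\omega,x)-1,R))$, and
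\[ \|\psi(\omega,x)-\psi(\omega,xg)\|_1\le\eps\qquad
(\omega\in\Omega,\ x\in\Gamma,\ g\in E). \]
\end{itemize}
\end{definition}

\begin{theorem}\label{gamma}
A group which has a height function has a $\gamma$-element.
\end{theorem}

The proof occupies Sections 7 and 8.

\section{Height functions}

\begin{proposition}\label{hA}
A group with property A has a height function.
\end{proposition}

\begin{proof}
Take $\Omega=\Gamma$, and let $h$ be a proper left invariant metric. Property A
gives $R$ and measures $\xi_y\in\Prob(\cB(y,R))$ with
$\|\xi_y-\xi_{yg}\|_1\le\eps$ for $g\in E$. Put
$\psi(\omega,x)=\omega\cdot\xi_{\omega^{-1}x}$.
\end{proof}

For these groups Theorem \ref{gamma} recovers a case of \cite{Tu}.

\begin{proposition}\label{hB}
Let $X$ be uniformly locally finite and weakly geodesic, and assume {\rm(B1)}.
If there is a coarse embedding $f:\Gamma\to X$, then $\Gamma$ has a height
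function.
\end{proposition}

\begin{proof}
Let $\Gamma$ act on $\Omega=\Gamma\times X$ by left translation on the first
factor. Take $r$ as in Lemma \ref{kernel}. For $\omega=(k,o)$ and $x\in\Gamma$,
put $y=f(k^{-1}x)$ and
\[ h(\omega,x)=2\,d(o,y)+r^{-1}d(o,f(1)). \]
A bound on $h(\omega,x)$ confines $o$ to a finite set, and then confines
$k^{-1}x$ to a finite set. Replacing $x$ by $xg$ moves $y$ by at most
$\ell(g)=\sup_kd(f(k),f(kg))$. This proves (H1).

For $o\in X$, choose $n(o)\in\Gamma$ so that $f(n(o))$ is a point of $f(\Gamma)$
nearest to $o$. Define an equivariant map $J:\Omega\to\Omega$ by
\[ J(k,o)=(k\,n(o),f(1)). \]
Given $\eps>0$, take $R_0$ and $\pi$ from Lemma \ref{kernel}, and put
$R_1=R_0+1/\eps$. Let $\chi$ be $0$ on $[0,R_0]$, equal to $1$ on
$[R_1,\infty)$, and affine in between. Set
\[ \psi(\omega,x)=\chi(d(o,y))\;\delta_k\otimes\pi(o,y)
+\big(1-\chi(d(o,y))\big)\;\delta_{J\omega}, \]
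where $\delta_k$ and $\delta_{J\omega}$ are Dirac masses. This map is
equivariant, and
\[ \|\psi(\omega,x)-\psi(\omega,xg)\|_1\le3\eps\,\ell(g). \]

On the support of the first term the height is at most $h(\omega,x)-2+1$, by
Lemma \ref{kernel}.a). The second term occurs only if $d(o,y)\le R_1$. In that
case $d(f(n(o)),f(k^{-1}x))\le2R_1$, so $n(o)^{-1}k^{-1}x$ lies in a finite set
depending only on $R_1$. Hence
\[ h(J\omega,x)=2\,d\big(f(1),f(n(o)^{-1}k^{-1}x)\big) \]
is bounded by a constant $R$. As $\eps$ is arbitrary, (H2) follows.
\end{proof}

From now on we fix a height function $(\Omega,h)$. By iterating the steps $\psi$
we obtain a random map from $\Omega_x(t+1)$ into $\Omega_x(t)$, whose law
becomes insensitive to $x$ as $t$ grows.

\begin{lemma}\label{kappa}
There are $T_1>0$ and positive measures $\kappa(\omega,x,t)$ on $\Omega$ of mass
at most $1$, equivariant in $(\omega,x)\in\Omega\times\Gamma$ and norm
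continuous in $t\in\R$, with the following properties.
\begin{itemize}
\item[a)] The measure $\kappa(\omega,x,t)$ is supported in
$\Omega_x(\max(t,T_1))$.
\item[b)] It has mass $1$ if $\omega\in\Omega_x(t+1)$. For fixed $x$ and for $t$
in a bounded set, it vanishes for $\omega$ outside a fixed finite set.
\item[c)] For each $g\in\Gamma$, the supremum of
$\|\kappa(\omega,x,t)-\kappa(\omega,xg,t')\|_1$, over all $\omega$, $x$ and $t'$
with $|t-t'|\le|g|$, tends to $0$ as $t\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $E_1\subset E_2\subset\cdots$ be finite sets exhausting $\Gamma$. Take
$\psi_n$ and $R_n$ from (H2), for $E_n$ and $\eps=1/(n(n+1))$. Let
$\widetilde\psi_n(\omega,x)$ be the law, after $n+1$ steps, of the Markov chain
started at $\omega$ with transition kernel $\psi_n(\cdot,x)$. It is supported in
$\Omega_x(\max(h(\omega,x)-n-1,R_n))$. Changing the steps one at a time, we get
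\[ \|\widetilde\psi_n(\omega,x)-\widetilde\psi_n(\omega,xg)\|_1\le1/n
\qquad(g\in E_n). \]
Let $\chi_n$ be $1$ on $(-\infty,1]$, equal to $0$ on $[n+1,\infty)$, and affine
in between. The measure
\[ \kappa_n(\omega,x,t)=\chi_n(h(\omega,x)-t)\,\widetilde\psi_n(\omega,x) \]
is supported in $\Omega_x(\max(t,R_n))$ and satisfies b). For $g\in E_n$ and
$|t-t'|\le|g|$,
\[ \|\kappa_n(\omega,x,t)-\kappa_n(\omega,xg,t')\|_1\le(1+2|g|)/n . \]
Choose positive numbers $T_n\ge\max(R_n,R_{n+1})$ with $T_{n+1}\ge T_n+n$. Put
$\kappa=\kappa_1$ for $t\le T_1$, and
\[ \kappa=(1-\tau)\kappa_n+\tau\kappa_{n+1}\qquad
\text{for }t=(1-\tau)T_n+\tau T_{n+1},\ \ 0\le\tau\le1 . \]
Then a) and b) hold. Assertion c) follows from the estimate on $\kappa_n$, since
the interpolation coefficients have slope at most $1/n$ on $[T_n,T_{n+1}]$.
\end{proof}

\section{The dual Dirac construction}

A finite group has the $\gamma$-element $1$, so we assume that $\Gamma$ is
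infinite. Let $\Hil$ be the real Hilbert space $\ell^2(\Omega)$, with the linear
action of $\Gamma$.

\subsection*{The Bott elements of $\Hil$}
We recall some facts from \cite{HKT,HK}; see also \cite[\S7]{KS}. The algebra
$\A(\Hil)$ is the inductive limit of the algebras
$C_0(\R)\,\widehat\otimes\,C_0(V,\mathrm{Cliff}(V))$, over the
finite-dimensional subspaces $V\subset\Hil$. It is a separable nuclear
$\Gamma$-algebra, which we regard as trivially graded. For $v\in\Hil$, the
functions
\[ (t,u)\mapsto t\,\widehat\otimes\,1+1\,\widehat\otimes\,(u-v) \]
define a self-adjoint unbounded multiplier $B_v$, and $gB_v=B_{gv}$. The
operator $B_0$ represents the Bott element
$\eta_\Hil\in KK_1^\Gamma(\C,\A(\Hil))$.

The scalar functions which are even in $t$ generate a central subalgebra of
$\A(\Hil)$ containing an approximate unit. In terms of the coordinate
$\rho=t^2+\|u\|^2$, this subalgebra is $C_0(Z)$, where
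\[ Z=\{z=(\rho,u)\in\R_+\times\Hil : \|u\|^2\le\rho\} \]
and $\Hil$ carries the weak topology. The sets $\{\rho\le T\}$ are compact. In
the fiber of $\A(\Hil)$ over $z$, the Clifford relations give
\[ B_v(z)^2=q_v(z):=\rho-2\langle u,v\rangle+\|v\|^2,\qquad
\|B_v(z)-B_{v'}(z)\|=\|v-v'\| . \]
We use the bounded multipliers $F_v=B_v/\max(q_v^{1/2},1/6)$. The element
$1-F_v^2$ is a function on $Z$ supported in the compact set $\{q_v\le1/36\}$,
and
\begin{equation}\label{lip}
\|F_v(z)-F_{v'}(z)\|\le\frac{2\|v-v'\|}{\max(q_v(z)^{1/2},1/6)} .
\end{equation}

\subsection*{The algebra $\A$}
To $z=(\rho,u)\in Z$ we associate the measure
\[ \lambda_z(\omega)=u(\omega)^2/\max(\rho,1) \]
on $\Omega$. Its mass is at most $1$, and each $\lambda_z(\omega)$ is continuous
in $z$. Put
\[ W=\{z\in Z : \lambda_z(\Omega)>1/2\},\qquad \A=C_0(W)\,\A(\Hil). \]
The set $W$ is open and invariant. It maps continuously and equivariantly to the
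space of measures on $\Omega$ with mass in $(1/2,1]$, on which $\Gamma$ acts
properly \cite[4.1]{KS}. So $\A$ is a proper $\Gamma$-algebra. It is an ideal of
$\A(\Hil)$, hence nuclear. We write $\iota:\A\to\A(\Hil)$ for the inclusion.

The norm of a multiplier of $\A$ is the supremum of its norms in the fibers.
Since $C_0(W)\subset\A$, \emph{a multiplier whose norms in the fibers tend to
$0$ at infinity in $W$ belongs to $\A$.}

\subsection*{The measures $\sigma_x(z)$}
We need a continuous substitute for the median of $h(\cdot,x)$ with respect to
$\lambda_z$. Let $G(s)=\max(0,1-4^{-s-1})$, and put
\[ M_x(t,z)=\sum_\omega\lambda_z(\omega)\,G(t-h(\omega,x)). \]
By (H1) the sum is finite, locally uniformly in $t$, so $M_x$ is continuous on
$\R\times Z$. As a function of $t$ it vanishes for $t\le-1$, is strictly
increasing where it is positive, and tends to $\lambda_z(\Omega)$. For $z\in W$,
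let $t_x(z)$ be the unique solution of $M_x(t,z)=1/2$.

\begin{lemma}\label{median}
\begin{itemize}
\item[a)] The function $t_x$ is continuous on $W$. We have $t_{gx}(gz)=t_x(z)$
and $|t_x-t_{xg}|\le|g|$.
\item[b)] For $t=t_x(z)$ we have $\lambda_z(\Omega_x(t+1))\ge1/2$ and
$\lambda_z(\Omega_x(t))\le2/3$.
\item[c)] The sets $W_x(T)=\{z\in W : t_x(z)\le T,\ \rho\le T\}$ are compact.
\item[d)] If a unit vector $v$ is supported in $\Omega_x(t_x(z))$, then
$q_v(z)>1/36$.
\end{itemize}
\end{lemma}

\begin{proof}
Assertion a) follows from the properties of $M_x$ listed above and from (H1).
Assertion b) holds because $G<1$, $G=0$ on $(-\infty,-1]$, and $G\ge3/4$ on
$\R_+$.

c) As $G<1$, the inequality $M_x(T,z)\ge1/2$ forces $z\in W$. So $W_x(T)$ is the
closed subset of $\{\rho\le T\}\subset Z$ defined by this inequality.

d) Let $b$ be the norm of the restriction of $u$ to $\Omega_x(t_x(z))$. By b),
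$b^2\le\frac23\max(\rho,1)$. We have
\[ q_v(z)\ge\rho-2b+1=(\rho-b^2)+(1-b)^2, \]
and both terms are nonnegative. If $\rho\ge1$, the first is at least $1/3$. If
$\rho\le1$, then $b<5/6$, so the second exceeds $1/36$.
\end{proof}

By Lemmas \ref{kappa}.b) and \ref{median}.b), the measure
\[ \sum_\omega\lambda_z(\omega)\,\kappa(\omega,x,t_x(z)) \]
has mass at least $1/2$. Let $\sigma_x(z)\in\Prob(\Omega)$ be its normalization.
Near any point of $W$ only finitely many $\omega$ contribute to the sum. Hence
$\sigma_x:W\to\ell^1(\Omega)$ is continuous for the \emph{norm} topology. We
have $\sigma_{gx}(gz)=g\,\sigma_x(z)$. Parts a) and c) of Lemma \ref{kappa},
together with Lemma \ref{median}.a), give
\begin{gather}
\operatorname{supp}\sigma_x(z)\subset\Omega_x(t_x(z))
\qquad\text{if }t_x(z)\ge T_1,\label{supp}\\
\lim_{T\to\infty}\ \sup_{t_x(z)\ge T}\|\sigma_x(z)-\sigma_{x'}(z)\|_1=0
\qquad(x,x'\in\Gamma).\label{slow}
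\end{gather}

\subsection*{The operator $F_x$}
We include two parameters which will serve for a homotopy. Let $\nu$ be a
finitely supported probability measure on $\Omega$, and let $\tau\in[0,1]$.
Define a unit vector of $\Hil$ by
\[ \Phi_x^{\nu,\tau}(z)=\big((1-\tau)\,\sigma_x(z)+\tau\nu\big)^{1/2}. \]
Recall that $\|\sigma^{1/2}-\sigma'^{1/2}\|_2^2\le\|\sigma-\sigma'\|_1$ for
positive measures $\sigma,\sigma'$. Thus $\Phi_x^{\nu,\tau}$ is norm continuous
on $W$. By \eqref{lip} and a partition of unity on $W$, there is a self-adjoint
multiplier $F_x^{\nu,\tau}$ of $\A$ whose image in the fiber over $z$ is
$F_v(z)$, with $v=\Phi_x^{\nu,\tau}(z)$. It is norm continuous in
$(\nu,\tau)\in\ell^1(\Omega)\times[0,1]$, and
$g(F_x^{\nu,\tau})=F_{gx}^{g\nu,\tau}$. For $\tau=0$ it does not depend on
$\nu$, and we denote it by $F_x$.

\begin{lemma}\label{compact}
For all $x,x'\in\Gamma$, the multipliers $1-(F_x^{\nu,\tau})^2$ and
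$F_x^{\nu,\tau}-F_{x'}^{\nu,\tau}$ belong to $\A$.
\end{lemma}

\begin{proof}
Write $v=\Phi_x^{\nu,\tau}(z)$. Since $v$ is a unit vector,
$q_v(z)\ge(\rho^{1/2}-1)^2$.

Choose $T\ge\max(T_1,4)$ so that $\nu$ is supported in $\Omega_x(T)$, and let
$z\in W\setminus W_x(T)$. If $\rho>T$, then $q_v(z)>1$. If $t_x(z)>T$, then $v$
is supported in $\Omega_x(t_x(z))$ by \eqref{supp}, so $q_v(z)>1/36$ by Lemma
\ref{median}.d). Therefore $1-(F_x^{\nu,\tau})^2$ vanishes outside the compact
set $W_x(T)$.

By \eqref{lip}, the norm of $F_x^{\nu,\tau}-F_{x'}^{\nu,\tau}$ in the fiber over
$z$ is at most
\[ \min\Big(12\,\|\sigma_x(z)-\sigma_{x'}(z)\|_1^{1/2},\
\frac4{|\rho^{1/2}-1|}\Big). \]
By \eqref{slow}, the supremum of this quantity outside $W_x(T)$ tends to $0$ as
$T\to\infty$.
\end{proof}

\begin{theorem}\label{dual}
Fix $x\in\Gamma$. The pair $(\A,F_x)$ defines an element
$\eta\in KK_1^\Gamma(\C,\A)$. For every proper $\Gamma$-space $Y$,
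\[ p_Y^*(\iota_*\eta)=p_Y^*(\eta_\Hil). \]
\end{theorem}

\begin{proof}
The first assertion is Lemma \ref{compact} for $\tau=0$, since $g(F_x)=F_{gx}$.

Choose a cut-off function $c$ on $Y$ and a point $\omega_0\in\Omega$. The
probability measures
\[ \nu_y=\sum_{g\in\Gamma}c(g^{-1}y)\,\delta_{g\omega_0} \]
are finitely supported, and the map $y\mapsto\nu_y$ is norm continuous and
equivariant. Consider the norm continuous family
$(y,\tau)\mapsto F_x^{\nu_y,\tau}$. Its translate by $g\in\Gamma$ is the family
$(y,\tau)\mapsto F_{gx}^{\nu_y,\tau}$. By Lemma \ref{compact}, it is therefore a
homotopy of cycles for $RKK_1^\Gamma(Y;\C,\A)$. At $\tau=0$ it represents
$p_Y^*(\eta)$. At $\tau=1$ it is the restriction to $\A$ of the exactly
equivariant family $F_{v_y}$, where $v_y=\nu_y^{1/2}$.

For a unit vector $v$ we have $q_v(z)=(\rho-\|u\|^2)+\|u-v\|^2$. If this is at
most $1/36$, then $\|u\|^2\ge25/36$ and $\rho\le\|u\|^2+1/36$, so $z\in W$.
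Hence $1-F_{v_y}^2$, as an element of $\A(\Hil)$, lies in the ideal $\A$. It
follows that the family $F_{v_y}$ defines the same element of
$RKK_1^\Gamma(Y;\C,\A(\Hil))$ whether it acts on $\A$ or on $\A(\Hil)$. Indeed,
a homotopy is given by its action on the module of continuous paths in
$\A(\Hil)$ which start in $\A$. Finally, the equivariant families $F_{sv_y}$ on
$\A(\Hil)$, $0\le s\le1$, join this cycle to $p_Y^*(\eta_\Hil)$.
\end{proof}

\section{End of the proofs}

The Dirac element is the one constructed in \cite[\S8]{KS}. We state that
construction in the form that we need.

\begin{proposition}[\cite{HK}, {\cite[\S8]{KS}}]\label{dirac}
Let $\A$ be a proper nuclear $\Gamma$-algebra and $\iota:\A\to\A(\Hil)$ an
equivariant homomorphism. There is $d\in KK_1^\Gamma(\A,\C)$ with the following
property. If $Y$ is a proper $\Gamma$-space and $\eta\in KK_1^\Gamma(\C,\A)$
satisfies $p_Y^*(\iota_*\eta)=p_Y^*(\eta_\Hil)$, then
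$p_Y^*(\eta\otimes_\A d)=1_Y$.
\end{proposition}

\begin{proof}
Higson and Kasparov construct an equivariant extension of $\A(\Hil)$ by an
algebra which is $KK^\Gamma$-equivalent to $\C$; it is extension (1) of
\cite[\S8]{KS}. By \cite[5.7]{KS}, this extension has connecting maps $\partial$
for the functors $KK^\Gamma(\A,\cdot)$, $RKK^\Gamma(Y;\A,\cdot)$ and
$RKK^\Gamma(Y;\C,\cdot)$. They commute with $p_Y^*$, and with Kasparov products
on the left \cite[5.10]{KS}. The proof of \cite[8.2]{KS} shows that
$\partial(p_Y^*\eta_\Hil)=\pm1_Y$, with a sign independent of $Y$. That
computation is written for a Rips complex $Y$, but it uses only the properness
of $Y$. Put $d=\pm\partial[\iota]$, with the same sign. Then
\[ p_Y^*(\eta\otimes_\A d)=\pm\partial\big(p_Y^*(\iota_*\eta)\big)
=\pm\partial(p_Y^*\eta_\Hil)=1_Y.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorems \ref{gamma} and \ref{main}]
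Theorem \ref{gamma} follows from Theorem \ref{dual} and Proposition \ref{dirac}.

In Theorem \ref{main} we may assume, by Section 3, that $X$ is uniformly locally
finite, and that it either has quasi-convex balls or satisfies b). In the first
case $\Gamma$ has property A by Theorem \ref{propA}, so it has a height function
by Proposition \ref{hA}. In the second case it has a height function by
Proposition \ref{hB}. Theorem \ref{gamma} and Proposition \ref{split} now apply.
\end{proof}

It remains to see that the other combinations of hypotheses place no restriction
on the group.

\begin{proposition}\label{all}
Every finitely generated group $\Gamma$ acts properly and isometrically on
\begin{itemize}
\item[a)] a geodesic space of bounded coarse geometry;
\item[b)] a space of bounded coarse geometry satisfying {\rm(B1)};
\item[c)] a proper geodesic space satisfying {\rm(B1)} and {\rm(B2$'$)}.
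\end{itemize}
\end{proposition}

\begin{proof}
a) Take a Cayley graph, and let $d$ be the word metric.

b) Take $(\Gamma,\sqrt d\,)$. For a quadruple as in (B1), the four word
distances from $\{x,y\}$ to $\{z,t\}$ differ by at most $r^2$, and they tend to
infinity with $R$. So the differences between their square roots tend to $0$.

c) Take the graph with vertex set $\Gamma\times\mathbf N$ in which $(g,n)$ is
joined to $(g,n+1)$, and to $(g',n)$ when $0<d(g,g')\le2^n$. It is locally
finite, and $\Gamma$ acts properly on it. It is hyperbolic by
\cite[Theorem 3.8]{GM}. By \cite[2.3]{KS} it is bolic, hence weakly bolic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
The two sets are sufficient by Theorem \ref{main}. A set of conditions which
contains neither of them is contained in one of
\[ \{\mathrm{(BG)},\mathrm{(WG)}\},\qquad\{\mathrm{(BG)},\mathrm{(B1)}\},\qquad
\{\mathrm{(WG)},\mathrm{(B1)},\mathrm{(B2')}\}. \]
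By \cite{OA}, there is a finitely generated group for which
$\beta^{\C}_{\rm red}$ is not injective. Proposition \ref{all}, applied to this
group, shows that none of these three sets is sufficient.
\end{proof}

\end{document}
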